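\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cF}{\mathscr{F}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Exactly regular projections]
{Exactly regular projections on worm domains and on smooth pseudoconvex domains}
\author{Claude}
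\date{Autonomous unpublished manuscript}


\begin{abstract}
We exhibit a projection onto the whole Bergman space of the unbounded worm domain which is bounded on all the Sobolev spaces $W^{k,p}$, $1\le p<\infty$. We also show that every smoothly bounded pseudoconvex domain in $\C^n$ carries a projection onto its Bergman space which is bounded on $W^s$ for all $s\ge0$ at once. Both operators can be taken arbitrarily close to the Bergman projection on $L^2$. As a consequence, on smoothly bounded pseudoconvex domains there is a linear solution operator for $\dbar$, in every degree, which loses no derivative at any Sobolev level.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns projections onto holomorphic functions on the model worm domains
\[
D_\beta=\big\{(z_1,z_2)\in\C^2:\ \re\big(z_1e^{-i\log|z_2|^2}\big)>0,\ \big|\log|z_2|^2\big|<\beta-\pi/2\big\},
\]
where $\beta>\pi/2$, and on smoothly bounded pseudoconvex domains. In both settings the orthogonal projection can be irregular. Following Kiselman's work \cite{Ki91} on a truncated worm, Barrett \cite{Ba92} showed that the Bergman projection of $D_\beta$ does not preserve the Sobolev space $W^s$ when $s\ge\pi/(2\beta-\pi)$. He deduced the same for the smooth worms of Diederich and Forn\ae ss \cite{DF77}, on which Christ \cite{Ch96} then disproved Condition $R$. Krantz and Peloso \cite{KP08} found that for $\beta>\pi$ the Bergman projection of $D_\beta$ is bounded on $L^p$ only for $p$ in a bounded interval about $2$.

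Barrett, Ehsani and Peloso \cite{BEP} proposed to regain regularity by giving up orthogonality. Write $\rho_\theta(z)=(z_1,e^{i\theta}z_2)$, and let $B_j(D_\beta)$ consist of the functions in the Bergman space with $f\circ\rho_\theta=e^{ij\theta}f$. For each $j\in\mathbb Z$ they built a projection of $L^2(D_\beta)$ onto $B_j(D_\beta)$ which maps $W^s_{\mathscr D}$, the closure of $C_0^\infty(D_\beta)$ in $W^s$, into $W^s$ for all $s\ge0$. Their final section leaves two problems. One is to replace $W^s_{\mathscr D}$ by $W^s$. The other is to project onto the entire Bergman space; their bounds grow exponentially in $|j|$, so their operators could not be summed. Substitutes for the Bergman projection have since been studied on the Hartogs triangle and on other Reinhardt domains \cite{EM19,CE24}.

On a smoothly bounded pseudoconvex domain, Kohn's weighted theory \cite{Ko73} supplies a projection, and a solution operator for $\dbar$, bounded on $W^s$ for $s$ in any prescribed finite interval. These operators change with the interval. Boas and Straube \cite[Section 3]{BS99} report Sibony's construction of a single linear solution operator with an arbitrarily small loss of derivatives, and they record as open whether the loss can be removed at all levels simultaneously. Ehsani related this question to the existence of regular projections \cite{Eh14}, and his preprint \cite{Eh15} states an affirmative answer for $(0,1)$-forms on domains in $\C^2$. We do not use these two papers.

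Here we solve both problems of \cite{BEP}, and we answer the question in \cite{BS99} in all dimensions and degrees.

For a domain $\Omega$ put $B^p(\Omega)=L^p(\Omega)\cap\mathcal O(\Omega)$ and $B=B^2$, and let $\bP$ be the Bergman projection. The space $W^{k,p}(\Omega)$ consists of the functions whose weak derivatives of order at most $k$ lie in $L^p(\Omega)$, and $W^k=W^{k,2}$. For non-integer $s>0$ we obtain $W^s$ by complex interpolation between the neighboring integer levels; on a smoothly bounded domain this is the usual space. A \emph{projection onto} a closed subspace $Z$ is a bounded linear operator with values in $Z$ which is the identity on $Z$. We write $Z_q$ for the space of $\dbar$-closed forms in $L^2_{(0,q)}(\Omega)$ and $\bP_q$ for the orthogonal projection onto it, so that $Z_0=B(\Omega)$ and $\bP_0=\bP$.

\begin{main}
Let $\varepsilon>0$.

\textup{(A)} For each $\beta>\pi/2$ there is a projection $\bT$ of $L^2(D_\beta)$ onto $B(D_\beta)$, with $\|\bT-\bP\|_{L^2\to L^2}<\varepsilon$, such that
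\[
\bT:W^s(D_\beta)\to W^s(D_\beta)
\]
is bounded for every $s\ge0$. It is given by explicit integrals and commutes with the rotations $\rho_\theta$. For every $1\le p<\infty$ the same integrals define a projection of $L^p(D_\beta)$ onto $B^p(D_\beta)$ which is bounded on $W^{k,p}(D_\beta)$ for all integers $k\ge0$.

\textup{(B)} Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $0\le q\le n$. There is a projection $\bT_q$ of $L^2_{(0,q)}(\Omega)$ onto $Z_q$, with $\|\bT_q-\bP_q\|_{L^2\to L^2}<\varepsilon$, such that
\[
\bT_q:W^s_{(0,q)}(\Omega)\to W^s_{(0,q)}(\Omega)
\]
is bounded for every $s\ge0$.
\end{main}

Part (A) contains the theorem of \cite{BEP}, now on all of $W^s$ and with bounds independent of $j$ (Corollary \ref{modes}). Part (B) applies in particular to the Diederich--Forn\ae ss worms. It has the following consequence, proved in the form of a homotopy formula in Theorem \ref{homotopy}.

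\begin{maincor}
Let $\Omega$ be as in \textup{(B)} and $1\le q\le n$. There is one linear operator $\bH_q$, bounded from $W^s_{(0,q)}(\Omega)$ to $W^s_{(0,q-1)}(\Omega)$ for every $s\ge0$, such that $\dbar\bH_qf=f$ for all $f\in Z_q$.
\end{maincor}

For (A) we avoid Fourier series in $z_2$. The domain $D_\beta$ is swept out by two transverse families of half-planes, and its Bergman projection is the product of the Bergman projections along them. We modify the two one-variable kernels. Both receive a weight of Forelli--Rudin type \cite{FR74}, and the second is also multiplied by a holomorphic Gaussian equal to $1$ on the diagonal. Factors of this kind are familiar from weighted integral formulas \cite{BA82}, and a Gaussian in the Fourier variable occurs in the correction term of \cite{BEP}.

For (B) we join Kohn's projections by a Mittag-Leffler argument. That scheme is the one used to solve $\dbar$ in $C^\infty(\overline\Omega)$ (see \cite[Section 3]{BS99}) and in the splitting theory of Fr\'echet spaces (see \cite{PV95}). What prevents a loss of derivatives is Lemma \ref{truncate}, which approximates an operator of finite regularity, in operator norm, by operators bounded at all levels.

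\section{Reproducing kernels on the half-plane}\label{halfplane}

Let $\HH=\{\re\zeta>0\}$. For $\zeta,\eta\in\HH$ we write $x=\re\zeta$ and $x'=\re\eta$. Logarithms and powers are principal. For $0\le\delta\le1$ set
\begin{align*}
k_\delta(\zeta,\eta)&=\frac{1+\delta}{\pi}\,\frac{(2x')^\delta}{(\zeta+\overline\eta)^{2+\delta}},\\
g_\delta(\zeta,\eta)&=k_\delta(\zeta,\eta)\,e^{-\delta(\log\zeta-\log\eta)^2},
\end{align*}
and let $K_\delta$, $G_\delta$ be the operators with these kernels with respect to area measure $dA(\eta)$. Thus $K_0=G_0$ is the Bergman projection of $\HH$. Both kernels are homogeneous of degree $-2$ under positive dilations, and $K_\delta$ commutes with vertical translations.

Since $x'\le|\zeta+\overline\eta|$ and $|\arg\zeta-\arg\eta|<\pi$, we have
\begin{equation}\label{gauss}
|k_\delta(\zeta,\eta)|\le\frac{4}{\pi|\zeta+\overline\eta|^2},\qquad
|g_\delta(\zeta,\eta)|\le e^{\pi^2}e^{-\delta(\log|\zeta/\eta|)^2}|k_\delta(\zeta,\eta)|.
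\end{equation}
The following estimate is classical.

\begin{lemma}\label{schur}
Let $1\le p<\infty$, $a>-1/p$ and $b>1/p-1$. Then the kernel $x^a(x')^b|\zeta+\overline\eta|^{-2-a-b}$ defines a bounded operator on $L^p(\HH)$.
\end{lemma}

\begin{proof}
As $a+b>-1$, we have $\int_\R|x+x'+iy|^{-2-a-b}dy=C(x+x')^{-1-a-b}$. By Young's inequality in the imaginary parts it suffices to bound the operator on $L^p(0,\infty)$ with kernel $x^a(x')^b(x+x')^{-1-a-b}$. The substitution $x'=rx$ and Minkowski's inequality bound its norm by
\[
\int_0^\infty r^{b-1/p}(1+r)^{-1-a-b}\,dr<\infty.\qedhere
\]
\end{proof}

\begin{prop}\label{onevar}
Let $0<\delta\le1$, $1\le p<\infty$ and $c\in\R$.
\begin{enumerate}
\item[(i)] The kernels $|k_\delta(\zeta,\eta)|$ and $|g_\delta(\zeta,\eta)|\,|\eta/\zeta|^c$ define bounded operators on $L^p(\HH)$.
\item[(ii)] If $h\in L^p(\HH)$, then $K_\delta h$ is holomorphic. If $|\zeta|^ch\in L^p(\HH)$, then $G_\delta h$ is holomorphic. In either case the result equals $h$ when $h$ is holomorphic.
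\item[(iii)] On $L^2(\HH)$ we have $\|K_\delta-K_0\|+\|G_\delta-K_0\|\le C\delta$, with an absolute constant $C$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $k_\delta$ use Lemma \ref{schur} with $a=0$, $b=\delta$. By \eqref{gauss},
\begin{equation}\label{absorb}
|g_\delta(\zeta,\eta)|\,|\eta/\zeta|^c\le e^{\pi^2+c^2/(4\delta)}|k_\delta(\zeta,\eta)|,
\end{equation}
which takes care of the second kernel.

(ii) For $\zeta$ in a compact subset of $\HH$, both $|k_\delta(\zeta,\eta)|$ and $|g_\delta(\zeta,\eta)||\eta|^{-c}$ are at most $C(1+|\eta|)^{-2}$, a function in the dual of $L^p(\HH)$. The integrals are therefore holomorphic in $\zeta$.

The function $(x')^{-\delta}k_\delta(\zeta,\eta)$ is the reproducing kernel for the holomorphic functions in $L^2(\HH,(x')^\delta dA)$; it is the Cayley transform of the standard weighted kernel of the disc. Let $h\in B^p(\HH)$ and $h_t(\zeta)=h(\zeta+t)(1+t\zeta)^{-2}$ for $t>0$. The mean value inequality gives $|h_t(\zeta)|\le C_t(1+|\zeta|)^{-2}$, so $h_t$ lies in the weighted space and $K_\delta h_t=h_t$. Since $h_t\to h$ in $L^p(\HH)$ as $t\to0$, part (i) gives $K_\delta h=h$.

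Now suppose that $h$ is holomorphic and $|\zeta|^ch\in L^p(\HH)$, and fix $\zeta$. The function $\eta\mapsto h(\eta)e^{-\delta(\log\zeta-\log\eta)^2}$ belongs to $B^p(\HH)$. Reproducing it at $\zeta$ by means of $K_\delta$ yields $G_\delta h(\zeta)=h(\zeta)$.

(iii) Put $\Lambda=|\zeta+\overline\eta|^2/(xx')\ge4$. The quotients $|\zeta+\overline\eta|/x$ and $|\zeta+\overline\eta|/x'$ lie between $1$ and $\Lambda$. From $|\zeta|\le|\eta|+|\zeta+\overline\eta|$ we get $|\zeta/\eta|\le1+\Lambda$, and likewise $|\eta/\zeta|\le1+\Lambda$. Hence
\[
\Big|\log\frac{2x'}{\zeta+\overline\eta}\Big|+|\log\zeta-\log\eta|\le C\log\Lambda .
\]
Differentiating the kernels in $\delta$ and using \eqref{gauss}, we find for $0\le\delta\le1$
\[
|\partial_\delta k_\delta|+|\partial_\delta g_\delta|\le\frac{C(\log\Lambda)^2}{|\zeta+\overline\eta|^2}\le\frac{C'\Lambda^{1/8}}{|\zeta+\overline\eta|^2}=\frac{C'(xx')^{-1/8}}{|\zeta+\overline\eta|^{7/4}}.
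\]
Integrate in $\delta$ and apply Lemma \ref{schur} with $p=2$ and $a=b=-1/8$.
\end{proof}

\section{Modifying the Bergman projection of $D_\beta$}\label{construct}

Throughout Sections \ref{construct}--\ref{projection} we abbreviate
\[
u=\log|z_2|^2,\qquad\mu=\beta-\frac\pi2,\qquad\nu=\frac{\pi}{2\mu},\qquad\partial_j=\frac{\partial}{\partial z_j},\qquad\dbar_j=\frac{\partial}{\partial\overline z_j}.
\]

The first family of half-planes consists of the \emph{fibers} $\{(e^{iu}\zeta,z_2):\zeta\in\HH\}$, with $z_2$ fixed and $|u|<\mu$. Letting $K_\delta$ act on each fiber, we obtain
\begin{equation}\label{Pi}
\Pi^\delta f(e^{iu}\zeta,z_2)=\int_\HH k_\delta(\zeta,\eta)f(e^{iu}\eta,z_2)\,dA(\eta).
\end{equation}

The second family comes from the holomorphic flow
\[
\Phi_\tau(z)=(e^\tau z_1,e^{-i\tau/2}z_2),\qquad\tau\in\C .
\]
The map $\Phi_\tau$ replaces $u$ by $u+\im\tau$, and it multiplies $z_1e^{-iu}$ by the positive number $e^{\re\tau}$. So for $z\in D_\beta$ we have $\Phi_\tau(z)\in D_\beta$ exactly when $|u+\im\tau|<\mu$, and then $\Phi_\tau$ carries the fiber through $z$ onto the fiber through $\Phi_\tau(z)$. The orbits in $D_\beta$ are thus strips. To parametrize them by $\HH$, let $\Sigma=(-\pi/2,\pi/2)\times(\R/2\pi\mathbb Z)$ and define
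\[
\Xi(\zeta,\omega)=\Phi_{\nu^{-1}\log\zeta}(e^{i\theta},e^{i\varphi}),\qquad\zeta\in\HH,\quad\omega=(\theta,\varphi)\in\Sigma .
\]
Finally, put $\gamma=(1-i/2)\nu^{-1}-1$.

\begin{lemma}\label{coords}
The map $\Xi:\HH\times\Sigma\to D_\beta$ is a diffeomorphism, holomorphic in $\zeta$. In these coordinates
\begin{equation}\label{volume}
dV=\frac{|\zeta^\gamma|^2}{2\nu^2}\,dA(\zeta)\,d\theta\,d\varphi,\qquad
\nu\overline\zeta\frac{\partial}{\partial\overline\zeta}=\overline z_1\dbar_1+\frac i2\,\overline z_2\dbar_2 .
\end{equation}
\end{lemma}

\begin{proof}
The variable $\sigma=\nu^{-1}\log\zeta$ runs through the strip $|\im\sigma|<\mu$. If $z=\Xi(\zeta,\omega)$, then $\sigma=t+iu$ with $t=\log|z_1|$, and
\[
\log z_1=t+i(u+\theta),\qquad\log z_2=\frac u2+i\Big(\varphi-\frac t2\Big)\pmod{2\pi i}.
\]
Each $z\in D_\beta$ therefore determines $t$, $u$, $\theta=\arg(z_1e^{-iu})$ and $\varphi$ uniquely and smoothly. The same equations give $dV=\frac12|z_1z_2|^2\,dt\,du\,d\theta\,d\varphi$. The first formula follows because $|z_1z_2|=|\zeta^{\gamma+1}|$ and $dt\,du=\nu^{-2}|\zeta|^{-2}dA(\zeta)$. Both sides of the second formula equal $\partial/\partial\overline\sigma$, by the chain rule.
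\end{proof}

For $0<\delta\le1$ and integers $l\ge0$ we define
\begin{equation}\label{S}
\bS^\delta_lf(\Xi(\zeta,\omega))=\int_\HH g_\delta(\zeta,\eta)\Big(\frac\eta\zeta\Big)^{\gamma+l/\nu}f(\Xi(\eta,\omega))\,dA(\eta),
\end{equation}
and we write $\bS^\delta=\bS^\delta_0$. In other words, $\bS^\delta$ applies $G_\delta$ to $\zeta^\gamma f(\Xi(\zeta,\omega))$ and divides the result by $\zeta^\gamma$. The operators with $l\ge1$ will appear when we differentiate. The projection in part (A) of the Main Theorem is
\begin{equation}\label{T}
\bT^\delta=\bS^\delta\,\Pi^\delta ,
\end{equation}
with $\delta>0$ small.

\section{Mapping properties}\label{mapping}

Fix $0<\delta\le1$ and $1\le p<\infty$. Constants in this section may depend on $\beta,\delta,p$ and on the number of derivatives. Let $\cF^p$ be the space of $F\in L^p(D_\beta)$ with $\dbar_1F=0$ in the sense of distributions. Equivalently, $F$ is holomorphic on almost every fiber.

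\begin{prop}\label{propPi}
The operator $\Pi^\delta$ is bounded from $L^p(D_\beta)$ to $\cF^p$, fixes the elements of $B^p(D_\beta)$, and commutes with the rotations $\rho_\theta$. For every integer $l\ge0$,
\[
\|\partial_1^l\Pi^\delta f\|_{L^p(D_\beta)}\lesssim\|f\|_{W^{l,p}(D_\beta)}.
\]
\end{prop}

\begin{proof}
The first two assertions follow from Proposition \ref{onevar} and Fubini's theorem. The third holds because $\rho_\theta$ leaves $z_1$ and $u$ unchanged.

Write $\zeta=x+iy$. As $K_\delta$ is bounded on $L^p(\HH)$ and commutes with translation in $y$, taking difference quotients gives $\partial_y^lK_\delta h=K_\delta\partial_y^lh$ for $h\in W^{l,p}(\HH)$. On holomorphic functions $\partial_y=i\partial_\zeta$, so
\[
\|\partial_\zeta^lK_\delta h\|_{L^p(\HH)}\lesssim\|\partial_y^lh\|_{L^p(\HH)}.
\]
Apply this to $h(\zeta)=f(e^{iu}\zeta,z_2)$, which belongs to $W^{l,p}(\HH)$ for almost every $z_2$. Then raise to the power $p$ and integrate in $z_2$.
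\end{proof}

The next proposition shows that projecting along the orbits does not undo what was achieved along the fibers.

\begin{prop}\label{propS}
\begin{enumerate}
\item[(i)] Every $\bS^\delta_l$ is bounded on $L^p(D_\beta)$.
\item[(ii)] $\bS^\delta$ fixes the elements of $B^p(D_\beta)$ and commutes with the rotations $\rho_\theta$.
\item[(iii)] $\bS^\delta$ maps $\cF^p$ into $B^p(D_\beta)$. If $F\in\cF^p$ and $\partial_1^lF\in L^p(D_\beta)$, then
\begin{equation}\label{commute}
\partial_1^l\,\bS^\delta F=\bS^\delta_l\,\partial_1^lF .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
On $\HH$ we have $|\zeta^\gamma|\approx|\zeta|^{\re\gamma}$. So by \eqref{volume},
\begin{equation}\label{norm}
\|f\|_{L^p(D_\beta)}\approx\big\||\zeta|^{2\re\gamma/p}f\circ\Xi\big\|_{L^p(\HH\times\Sigma)} .
\end{equation}
Now (i) is Proposition \ref{onevar}(i), with $c=(1-2/p)\re\gamma+l/\nu$, applied for each $\omega$.

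For $f\in L^p(D_\beta)$ and almost every $\omega$, \eqref{norm} shows that $h(\zeta)=\zeta^\gamma f(\Xi(\zeta,\omega))$ satisfies $|\zeta|^{(2/p-1)\re\gamma}h\in L^p(\HH)$. By Proposition \ref{onevar}(ii), $\bS^\delta f$ is holomorphic in $\zeta$, and it equals $f$ if $f$ is holomorphic. Rotations act in these coordinates by translating $\varphi$, so they commute with $\bS^\delta$. This proves (ii). In view of \eqref{volume} we have also shown that
\begin{equation}\label{leaf}
\Big(\overline z_1\dbar_1+\frac i2\,\overline z_2\dbar_2\Big)\bS^\delta f=0
\end{equation}
in the sense of distributions, for every $f\in L^p(D_\beta)$.

To prove (iii) we express \eqref{S} through the flow. Let $z=\Xi(\zeta,\omega)$, so that $\zeta=|\zeta|e^{i\nu u}$, and substitute $\eta=\zeta e^{\nu\tau}$, where $|u+\im\tau|<\mu$. Then $\Xi(\eta,\omega)=\Phi_\tau(z)$ and $dA(\eta)=\nu^2|\zeta|^2e^{2\nu\re\tau}dA(\tau)$. By the homogeneity of $g_\delta$, the factor $|\zeta|^2$ cancels, and
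\begin{equation}\label{flow}
\bS^\delta_lf(z)=\int_\C m(u,\tau)\,e^{l\tau}f(\Phi_\tau(z))\,dA(\tau).
\end{equation}
Here
\[
m(u,\tau)=\nu^2e^{2\nu\re\tau+\nu\gamma\tau}\,g_\delta\big(e^{i\nu u},e^{i\nu u+\nu\tau}\big)\qquad\text{if }|u+\im\tau|<\mu,
\]
and $m$ and the integrand are zero otherwise. Note that $m$ does not depend on $z_1$.

Fix $0<\mu'<\mu$ and let $D'=D_\beta\cap\{|u|<\mu'\}$. For $|u|<\mu'$ and $\eta\in\HH$ we have $|e^{i\nu u}+\overline\eta|\ge\cos(\nu\mu')>0$. Hence \eqref{gauss} gives
\[
|m(u,\tau)|\le Ce^{C|\re\tau|-\delta\nu^2(\re\tau)^2},
\]
and $m(u,\tau)=0$ for $|\im\tau|\ge2\mu$. The real Jacobian of $\Phi_\tau$ is the constant $e^{2\re\tau+\im\tau}$. It follows that, for every $f\in L^p(D_\beta)$ and every $l$, the $L^p(D')$ norm of the integrand in \eqref{flow} is integrable in $\tau$. By Fubini's theorem, distributional derivatives on $D'$ may be taken under the integral sign.

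Let $F\in\cF^p$ and fix $\tau$. On each fiber $m(u,\tau)$ is constant, and where it is nonzero $\Phi_\tau$ maps that fiber onto another one by $z_1\mapsto e^\tau z_1$. Therefore
\[
\dbar_1\big[m\cdot F\circ\Phi_\tau\big]=0,\qquad
\partial_1^l\big[m\cdot F\circ\Phi_\tau\big]=m\,e^{l\tau}\,(\partial_1^lF)\circ\Phi_\tau .
\]
Integrating in $\tau$ gives $\dbar_1\bS^\delta F=0$, and also \eqref{commute} when $\partial_1^lF\in L^p$. These identities hold on $D'$ for each $\mu'$, and so on $D_\beta$. Since $z_2\ne0$ on $D_\beta$, \eqref{leaf} now forces $\dbar_2\bS^\delta F=0$. Thus $\bS^\delta F$ is holomorphic.
\end{proof}

\section{The projection $\bT^\delta$}\label{projection}

\begin{thrm}\label{thmA}
Let $\beta>\pi/2$, $0<\delta\le1$ and $1\le p<\infty$. Then $\bT^\delta$ is a projection of $L^p(D_\beta)$ onto $B^p(D_\beta)$ which commutes with the rotations $\rho_\theta$. For every integer $k\ge0$,
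\begin{equation}\label{sob}
\|\bT^\delta f\|_{W^{k,p}(D_\beta)}\lesssim\|f\|_{W^{k,p}(D_\beta)},\qquad f\in W^{k,p}(D_\beta).
\end{equation}
Moreover $\|\bT^\delta-\bP\|_{L^2\to L^2}\le C\delta$, where $C$ is an absolute constant.
\end{thrm}

\begin{proof}
The first assertion is immediate from Propositions \ref{propPi} and \ref{propS}. The same propositions give
\begin{equation}\label{z1}
\|\partial_1^l\bT^\delta f\|_{L^p}=\|\bS_l^\delta\,\partial_1^l\Pi^\delta f\|_{L^p}\lesssim\|f\|_{W^{l,p}} .
\end{equation}

For the derivatives in $z_2$ we use the generator $\Theta=i(z_2\partial_2-\overline z_2\dbar_2)$ of the rotations. If $f\in W^{1,p}$, then $(f\circ\rho_\theta-f)/\theta\to\Theta f$ in $L^p$ as $\theta\to0$. Hence $\Theta\bT^\delta f=\bT^\delta\Theta f$. Since $z_2$ is bounded on $D_\beta$, the field $\Theta$ maps $W^{k,p}$ boundedly to $W^{k-1,p}$. By induction, $\Theta^r\bT^\delta f=\bT^\delta\Theta^rf$ for $f\in W^{k,p}$ and $r\le k$.

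On holomorphic functions $z_2\partial_2=-i\Theta$, so that
\[
\partial_2^j=z_2^{-j}(-i\Theta)(-i\Theta-1)\cdots(-i\Theta-j+1).
\]
The factor $z_2^{-j}$ is bounded on $D_\beta$. For $l+j\le k$ we conclude from \eqref{z1} that
\[
\|\partial_1^l\partial_2^j\bT^\delta f\|_{L^p}\lesssim\sum_{r\le j}\|\partial_1^l\bT^\delta\Theta^rf\|_{L^p}\lesssim\sum_{r\le j}\|\Theta^rf\|_{W^{l,p}}\lesssim\|f\|_{W^{k,p}} .
\]
As $\bT^\delta f$ is holomorphic, this is \eqref{sob}.

Now take $p=2$, and define $\Pi^0$ and $\bS^0$ by \eqref{Pi} and \eqref{S} with $\delta=l=0$. By \eqref{volume}, the map $f\mapsto(\sqrt2\,\nu)^{-1}\zeta^\gamma f\circ\Xi$ is unitary from $L^2(D_\beta)$ onto $L^2(\HH\times\Sigma)$. It turns $\bS^\delta$ into $G_\delta$ acting in $\zeta$. In the same way $\Pi^\delta$ is unitarily equivalent to $K_\delta$ acting on the fibers. So $\Pi^0$ and $\bS^0$ are orthogonal projections, and Proposition \ref{onevar}(iii) gives
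\[
\|\bT^\delta-\bS^0\Pi^0\|_{L^2\to L^2}\le C\delta .
\]
Being a norm limit of projections onto $B(D_\beta)$, the operator $\bS^0\Pi^0$ is a projection onto $B(D_\beta)$. Its norm is at most $1$, so it is orthogonal. Hence $\bS^0\Pi^0=\bP$.
\end{proof}

Part (A) of the Main Theorem follows by taking $\delta$ small and interpolating between consecutive integers $k$.

To compare with \cite{BEP}, let $Q_jf=\frac1{2\pi}\int_{-\pi}^\pi e^{-ij\theta}f\circ\rho_\theta\,d\theta$.

\begin{cor}\label{modes}
For each $j\in\mathbb Z$, the operator $Q_j\bT^\delta$ is a projection of $L^2(D_\beta)$ onto $B_j(D_\beta)$. For every $s\ge0$ these projections are bounded on $W^s(D_\beta)$, uniformly in $j$, and $\sum_jQ_j\bT^\delta f$ converges to $\bT^\delta f$ in $W^s(D_\beta)$ whenever $f\in W^s(D_\beta)$.
\end{cor}

\begin{proof}
The operator $Q_j$ projects $B(D_\beta)$ onto $B_j(D_\beta)$. If $W^k$ is normed using the derivatives in $z$ and $\overline z$, the rotations act on it as a strongly continuous unitary group. So the $Q_j$ are mutually orthogonal projections of $W^k$ whose sum converges strongly to the identity. By interpolation, the $Q_j$ and their finite sums are contractions on $W^s$, and the strong convergence persists by density. Now apply Theorem \ref{thmA}.
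\end{proof}

\section{The case of smoothly bounded domains}\label{smooth}

In this section $\Omega\subset\C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary. Let $\bP_{q,t}$ be the projection onto $Z_q$ which is orthogonal for the weight $e^{-t|z|^2}$. For $q\ge1$ let $\bU_{q,t}=\dbar^*_tN_{q,t}$ be the canonical solution operator for the same weight, so that $\dbar\bU_{q,t}f=f$ for $f\in Z_q$. Since $\Omega$ is bounded, these operators are bounded in the unweighted $L^2$ norms. Pseudoconvexity is used only through the following result of Kohn \cite{Ko73}; see also \cite[Section 6.1]{CS01} and \cite[Section 5.1]{St10}.

\begin{thrm}[Kohn]\label{kohn}
For every integer $N\ge1$ there is a $t_N$ with the following property. If $t\ge t_N$ and $0\le k\le N$, then $\bP_{q,t}$ is bounded on $W^k_{(0,q)}(\Omega)$ for $0\le q\le n$, and $\bU_{q,t}$ is bounded from $W^k_{(0,q)}(\Omega)$ to $W^k_{(0,q-1)}(\Omega)$ for $1\le q\le n$.
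\end{thrm}

Fix $q$ and regard $(0,q)$-forms as vector-valued functions. For an operator $A$, let $\|A\|_k$ be its norm on $W^k$. We write $\cL_N$ for the algebra of bounded operators on $L^2_{(0,q)}(\Omega)$ with $\|A\|_k<\infty$ for $k=0,\dots,N$, and we put $\cL_\infty=\bigcap_N\cL_N$. By interpolation, the members of $\cL_\infty$ are bounded on $W^s$ for all real $s\ge0$.

\begin{lemma}\label{truncate}
Let $N\ge1$, $A\in\cL_N$ and $\varepsilon>0$. Then there is an $A'\in\cL_\infty$ such that $\|A-A'\|_k<\varepsilon$ for $k=0,\dots,N-1$.
\end{lemma}

\begin{proof}
Let $E$ be Stein's extension operator \cite[Chapter VI]{St70}, which is bounded from $W^k(\Omega)$ to $W^k(\R^{2n})$ for all $k\ge0$. Let $r$ denote restriction to $\Omega$, so that $rE=I$. The operator $\widetilde A=EAr$ is bounded on $L^2(\R^{2n})$ and on $W^N(\R^{2n})$, and $r\widetilde AE=A$.

Let $\Delta_j$ be the orthogonal projection of $L^2(\R^{2n})$ onto the functions with Fourier transform supported in $\{2^{j-1}\le|\xi|<2^j\}$ if $j\ge1$, and in $\{|\xi|<1\}$ if $j=0$. Put $\Delta_j=0$ for $j<0$. On $W^k(\R^{2n})$ we use the equivalent norm
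\[
\Big(\sum_j4^{jk}\|\Delta_jf\|_{L^2}^2\Big)^{1/2}.
\]
With $M=\max(\|\widetilde A\|_0,\|\widetilde A\|_N)$ we then have
\[
\|\Delta_j\widetilde A\Delta_i\|_0\le M\min\big(1,2^{-N(j-i)}\big).
\]

For $l\in\mathbb Z$ consider the $l$-th diagonal $A_l=\sum_i\Delta_{i+l}\widetilde A\Delta_i$. Its terms act on mutually orthogonal subspaces and have mutually orthogonal ranges. Hence, for every $k\ge0$,
\begin{equation}\label{diag}
\|A_l\|_k\le2^{lk}\sup_i\|\Delta_{i+l}\widetilde A\Delta_i\|_0\le M\,2^{lk}\min\big(1,2^{-Nl}\big).
\end{equation}
Let $L\ge0$ be an integer. By \eqref{diag}, the series $C_L=\sum_{l>L}A_l$ converges in operator norm on $W^k$ for $0\le k\le N-1$, and
\begin{equation}\label{tail}
\|C_L\|_k\le M\sum_{l>L}2^{-l(N-k)}\le M2^{-L}.
\end{equation}
In particular $\widetilde A-C_L$ is bounded on $L^2$.

Now let $k\ge1$ be arbitrary. By \eqref{diag}, the series $\sum_{l\le L}A_l$ converges in operator norm on $W^k$. Its sum and $\widetilde A-C_L$ are both continuous from $W^k$ to $L^2$. They have the same blocks, namely $\Delta_j\widetilde A\Delta_i$ for $j-i\le L$ and zero for $j-i>L$. Thus they agree on $W^k$, and $\widetilde A-C_L$ is bounded on $W^k$.

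It follows that $A'=r(\widetilde A-C_L)E$ belongs to $\cL_\infty$. Since $A-A'=rC_LE$, estimate \eqref{tail} finishes the proof when $L$ is large.
\end{proof}

An approximation of a projection need not be a projection, but it is easily corrected. Let $\bR$ be a projection onto $Z_q$. For any bounded operator $A$, the operator
\[
\Gamma_\bR(A)=\bR+\bR A(I-\bR)
\]
takes values in $Z_q$ and fixes $Z_q$, so it is again a projection onto $Z_q$. If $\bY$ is any projection onto $Z_q$, then $\bR\bY=\bY$ and $\bY\bR=\bR$. Hence $\Gamma_\bR(\bY)=\bY$, and
\begin{equation}\label{correct}
\Gamma_\bR(A)-\bY=\bR(A-\bY)(I-\bR).
\end{equation}

\begin{lemma}\label{start}
For every $\varepsilon>0$ there is a projection $\bY_1\in\cL_1$ onto $Z_q$ such that $\|\bY_1-\bP_q\|_0<\varepsilon$.
\end{lemma}

\begin{proof}
Let $\bR=\bP_{q,t}$ with $t\ge t_1$. Its adjoint for the unweighted inner product is $\bR^*=e^{-t|z|^2}\bR\,e^{t|z|^2}$. So $\bR$ and $\bR^*$ both belong to $\cL_1$. We have $\bP_q\bR=\bR$, and taking adjoints in $\bR\bP_q=\bP_q$ gives $\bP_q\bR^*=\bP_q$. This yields the identity of Kerzman and Stein \cite{KS78},
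\[
\bP_q(I+\bR-\bR^*)=\bR .
\]
The operator $\bR-\bR^*$ is skew-adjoint. By the spectral theorem and the Weierstrass approximation theorem, $I+\bR-\bR^*$ is invertible on $L^2$, and its inverse is a norm limit of polynomials in $\bR-\bR^*$. Hence there are operators $A\in\cL_1$ with $\|A-\bP_q\|_0$ as small as we please. By \eqref{correct}, we may take $\bY_1=\Gamma_\bR(A)$.
\end{proof}

\begin{thrm}\label{thmB}
For every $\varepsilon>0$ there is a projection $\bT_q\in\cL_\infty$ onto $Z_q$ such that $\|\bT_q-\bP_q\|_0<\varepsilon$.
\end{thrm}

\begin{proof}
Take $\bY_1$ from Lemma \ref{start}, with $\|\bY_1-\bP_q\|_0<\varepsilon/2$. We construct projections $\bY_N\in\cL_N$ onto $Z_q$ such that
\begin{equation}\label{cauchy}
\|\bY_{N+1}-\bY_N\|_k\le2^{-N-1}\varepsilon,\qquad k=0,\dots,N-1.
\end{equation}
Suppose that $\bY_N$ has been chosen. By Theorem \ref{kohn} there is a projection $\bR\in\cL_{N+1}$ onto $Z_q$. After fixing $\bR$, use Lemma \ref{truncate} to find $A'\in\cL_\infty$ with
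\[
\|\bR\|_k\,\|A'-\bY_N\|_k\,\|I-\bR\|_k\le2^{-N-1}\varepsilon,\qquad k=0,\dots,N-1.
\]
Then $\bY_{N+1}=\Gamma_\bR(A')$ is a projection onto $Z_q$ which belongs to $\cL_{N+1}$, and \eqref{cauchy} follows from \eqref{correct}.

For each fixed $k$, the operators $\bY_N$ with $N\ge k+1$ are bounded on $W^k$, and by \eqref{cauchy} they form a Cauchy sequence in the norm $\|\cdot\|_k$. The limit $\bT_q$ of the $\bY_N$ on $L^2$ is therefore bounded on every $W^k$. It takes values in the closed subspace $Z_q$ and fixes $Z_q$. Finally,
\[
\|\bT_q-\bP_q\|_0<\frac\varepsilon2+\sum_{N\ge1}2^{-N-1}\varepsilon=\varepsilon .\qedhere
\]
\end{proof}

This completes the proof of the Main Theorem. We turn to the $\dbar$-equation, and write $\dbar^*N_q$ for the unweighted canonical solution operator.

\begin{thrm}\label{homotopy}
Let $\varepsilon>0$. There are projections $\bT_0,\dots,\bT_n$ as in Theorem \ref{thmB}, and linear operators $\bH_1,\dots,\bH_n$, with the following properties.
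\begin{enumerate}
\item[(i)] $\bH_q:W^s_{(0,q)}(\Omega)\to W^s_{(0,q-1)}(\Omega)$ is bounded for every $s\ge0$.
\item[(ii)] If $f\in L^2_{(0,q)}(\Omega)$ and $\dbar f\in L^2_{(0,q+1)}(\Omega)$, then, with $\bH_{n+1}=0$,
\[
f=\dbar\bH_qf+\bH_{q+1}\dbar f\quad(1\le q\le n),\qquad f=\bT_0f+\bH_1\dbar f\quad(q=0).
\]
In particular $\dbar\bH_qf=f$ for $f\in Z_q$, $q\ge1$.
\item[(iii)] $\|\bH_q-\dbar^*N_q\|_{L^2\to L^2}<\varepsilon$.
\end{enumerate}
\end{thrm}

\begin{proof}
Choose the $\bT_q$ by Theorem \ref{thmB} and set
\[
\bH_q=(I-\bT_{q-1})\,\bU_{q,t}\,\bT_q .
\]
This operator does not depend on $t$. Indeed, $\bU_{q,t}\bT_qf$ and $\bU_{q,t'}\bT_qf$ both solve $\dbar v=\bT_qf$, so their difference lies in $Z_{q-1}$ and is annihilated by $I-\bT_{q-1}$. To estimate $\bH_q$ on $W^k$ we may therefore choose $t$ according to $k$. Theorem \ref{kohn} and interpolation give (i).

Since $\bT_{q-1}$ takes values in $Z_{q-1}$, we have $\dbar\bH_qf=\bT_qf$. Let $f$ be as in (ii), with $q<n$. Then $\dbar f\in Z_{q+1}$ and $\bU_{q+1,t}\dbar f-f\in Z_q$, so
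\[
\bH_{q+1}\dbar f=(I-\bT_q)\bU_{q+1,t}\dbar f=(I-\bT_q)f .
\]
For $q=n$ the same identity holds because $\bT_n=I$. This proves (ii).

The operator $\dbar^*N_q$ vanishes on $Z_q^\perp$, and on $Z_q$ it gives the solution orthogonal to $Z_{q-1}$. Thus $\dbar^*N_q=(I-\bP_{q-1})\bU_{q,t}\bP_q$. Keeping $t$ fixed, we obtain (iii) by taking each $\bT_q$ sufficiently close to $\bP_q$.
\end{proof}

\section{Remarks}

The distance $\varepsilon$ in the Main Theorem cannot be reduced to zero, by \cite{Ba92}. The construction shows where the obstruction sits on $D_\beta$. By \eqref{S} and \eqref{commute}, each derivative in $z_1$ multiplies the kernel on the orbits by $(\eta/\zeta)^{1/\nu}$. The Bergman kernel of the half-plane tolerates only small powers of $|\eta/\zeta|$, while the Gaussian absorbs all of them by \eqref{absorb}.

Nor can the solution operators of Theorem \ref{homotopy} gain derivatives in general. If $\bH_1$ mapped $L^2_{(0,1)}$ into $W^s$ for some $s>0$ on a smooth worm, then $\dbar^*N_1=(I-\bP_0)\bH_1\bP_1$ would be compact. In $\C^2$ this makes $N_1$ compact, and the Bergman projection would then be regular (see \cite[Chapter 4]{St10}), contrary to \cite{Ba92}.

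If $\Omega$ is invariant under a compact group of unitary transformations, the projections in (B) can be chosen to commute with the group. It suffices to average the conjugates of $\bT_q$. Each conjugate is a projection onto $Z_q$ at the same distance from $\bP_q$, and their Sobolev norms are uniformly bounded. So on the smooth worm we may arrange that $\bT_0$ respects the Fourier decomposition in $z_2$.

Part (B) has a counterpart on the boundary. The Poisson extension $\mathcal P$ is an isomorphism of $W^s(b\Omega)$ onto the harmonic functions in $W^{s+1/2}(\Omega)$ for each $s\ge0$. Hence $\mathcal P^{-1}\bT_0\mathcal P$ is a projection of $L^2(b\Omega)$ onto the Hardy space which is bounded on every $W^s(b\Omega)$, $s\ge0$.

Unlike \eqref{T}, the projections in (B) are obtained by a limiting process, and the argument is confined to $p=2$. We do not know whether the smooth worm carries a single projection onto its Bergman space which is bounded on $L^p$ for all $1<p<\infty$.

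\begin{thebibliography}{99}

\bibitem{Ba92} D. E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BEP} D. E. Barrett, D. Ehsani and M. M. Peloso, \emph{Regularity of projection operators attached to worm domains}, Doc. Math. \textbf{20} (2015); arXiv:1408.0082.

\bibitem{BA82} B. Berndtsson and M. Andersson, \emph{Henkin--Ramirez formulas with weight factors}, Ann. Inst. Fourier \textbf{32} (1982), 91--110.

\bibitem{BS99} H. P. Boas and E. J. Straube, \emph{Global regularity of the $\dbar$-Neumann problem: a survey of the $L^2$-Sobolev theory}, in Several Complex Variables, MSRI Publ. \textbf{37}, Cambridge Univ. Press, 1999, 79--111.

\bibitem{CE24} D. Chakrabarti and L. D. Edholm, \emph{Projections onto $L^p$-Bergman spaces of Reinhardt domains}, Adv. Math. \textbf{451} (2024).

\bibitem{CS01} S.-C. Chen and M.-C. Shaw, \emph{Partial Differential Equations in Several Complex Variables}, AMS/IP Stud. Adv. Math. \textbf{19}, 2001.

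\bibitem{Ch96} M. Christ, \emph{Global $C^\infty$ irregularity of the $\dbar$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem{DF77} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{EM19} L. D. Edholm and J. D. McNeal, \emph{Sobolev mapping of some holomorphic projections}, arXiv:1904.04383.

\bibitem{Eh14} D. Ehsani, \emph{The regularity of projection operators and solution operators to $\dbar$ on weakly pseudoconvex domains}, arXiv:1406.7379.

\bibitem{Eh15} D. Ehsani, \emph{Exact regularity of $\dbar$ on pseudoconvex domains in $\C^2$}, arXiv:1508.04915.

\bibitem{FR74} F. Forelli and W. Rudin, \emph{Projections on spaces of holomorphic functions in balls}, Indiana Univ. Math. J. \textbf{24} (1974), 593--602.

\bibitem{KS78} N. Kerzman and E. M. Stein, \emph{The Szeg\H o kernel in terms of Cauchy--Fantappi\`e kernels}, Duke Math. J. \textbf{45} (1978), 197--224.

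\bibitem{Ki91} C. O. Kiselman, \emph{A study of the Bergman projection in certain Hartogs domains}, Proc. Sympos. Pure Math. \textbf{52}, Part 3, Amer. Math. Soc., 1991, 219--231.

\bibitem{Ko73} J. J. Kohn, \emph{Global regularity for $\dbar$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{KP08} S. G. Krantz and M. M. Peloso, \emph{The Bergman kernel and projection on non-smooth worm domains}, Houston J. Math. \textbf{34} (2008), 873--950.

\bibitem{PV95} M. Poppenberg and D. Vogt, \emph{A tame splitting theorem for exact sequences of Fr\'echet spaces}, Math. Z. \textbf{219} (1995), 141--161.

\bibitem{St70} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.

\bibitem{St10} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Math. Soc., 2010.

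\end{thebibliography}

\end{document}
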